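\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\W}{\mathcal W}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vac}{\mathbf 1}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Feigin-Stoyanovsky type subspaces and $W$-algebras]
{Feigin-Stoyanovsky type subspaces and\\ rationality of minimal $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple Lie algebra of type $C_\ell$, $D_4$, $E_6$, $E_7$, $E_8$
or $F_4$, and let $\q$ be the centralizer of a maximal root vector. We prove
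that at every level $k$ the Feigin-Stoyanovsky type subspace
$U(\hat\q)v_{k\Lambda_0}\subset L(k\Lambda_0)$ is the associated graded algebra
of a simple minimal $W$-algebra. This gives defining relations and fermionic
character formulas for these $W$-algebras, and in type $C_\ell$ it gives
monomial bases and classical freeness. In types $D_4$, $E_6$, $E_7$, $E_8$ we
prove two conjectures of Arakawa and Moreau, on maximal ideals and on
rationality. The $W$-algebra is rational exactly when $k\leq h^\vee/6$, as Lee,
Sun and Wang predicted for the intermediate algebra $E_{7+1/2}$.
\end{abstract}
\maketitle

\section{Introduction}

Since the work of B.L.~Feigin and A.V.~Stoyanovsky \cite{FS}, standard modules
of affine Lie algebras have been studied through subspaces generated from the
highest weight vector by a loop subalgebra. Such a subspace has no conformal
vector, and yet it sometimes has the combinatorics of a simple vertex operator
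algebra. For $A_1^{(1)}$ its monomial basis matches the basis of the
$(2,2k+3)$ Virasoro minimal model \cite{FF}. M.~Primc found in \cite{P} that
the subspace for $B_2^{(1)}=C_2^{(1)}$ shares its basis and its presentation
with the $A_1^{(1)}$-module $L(k\Lambda_0)$, and with G.~Trup\v cevi\'c he
extended this coincidence to $C_{2\ell}^{(1)}$ and $C_\ell^{(1)}$ \cite{PT}.
K.~Kawasetsu \cite{Ka1}, \cite{Ka2} showed that the level $1$ subspace for the
intermediate Lie algebra $E_{7+1/2}\subset E_8$ has a modular character, which
is also a character of a $W$-algebra. From modular differential equations
K.~Lee, K.~Sun and H.~Wang \cite{LSW} predicted that $E_{7+1/2}$ has a vertex
operator algebra at higher levels $k$, with central charge $190k/(k+24)$, and
conjectured that it is rational if and only if $k\leq5$.

In this paper we prove a coincidence of this kind at all levels, and we use it
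to answer questions about $W$-algebras. Let $\g$ be of type $C_\ell$, $D_4$,
$E_6$, $E_7$, $E_8$ or $F_4$. Let $\q$ be the centralizer of the maximal root
vector $x_\theta$; for $E_8$ this is $E_{7+1/2}$. Set
$$
W(k\Lambda_0)=U(\hat\q)v_{k\Lambda_0}\subset L(k\Lambda_0).
$$
Let $\W_\kappa$ be the simple $W$-algebra attached to $\g$ and $x_\theta$ at
the level
\begin{equation}\label{E:kappa}
\kappa=\kappa_0+k,\qquad
\kappa_0=\begin{cases}-1/2&\text{for }C_\ell,\\
-h^\vee/6-1&\text{otherwise.}\end{cases}
\end{equation}
By Theorem~\ref{T:main} the algebra $\W_\kappa$ has a filtration for which
$$
\gr\W_\kappa\cong W(k\Lambda_0)
$$
as vertex algebras, and its only defining relations are the integrability
relations of its affine subalgebra.

It follows that $\W_\kappa$ has a fermionic character formula
(Corollary~\ref{C:fermionic}). In the other direction, the character of
$W(k\Lambda_0)$ satisfies a modular differential equation for every $k$, with
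the predicted central charge (Theorem~\ref{T:modular}). In type $C_\ell$ the
algebra $\W_\kappa$ is classically free, and it has a monomial basis given by
the difference conditions for $C_{2\ell-1}^{(1)}$ (Theorem~\ref{T:basis}). This
is the odd rank counterpart of \cite{P} and \cite{PT}.

In types $D_4$, $E_6$, $E_7$, $E_8$ the level $\kappa$ is an integer, and it is
not admissible when it is negative. T.~Arakawa and A.~Moreau \cite{AM} proved
that $\W_\kappa$ is $C_2$-cofinite. For $\kappa<0$ they conjectured that it is
rational, and that certain explicit singular vectors generate the maximal ideal
of the universal affine vertex algebra. Rationality for $k=1$ is due to
Kawasetsu \cite{Ka2}. We prove the conjecture on maximal ideals for these types
in Corollary~\ref{C:ideal}, and in Theorem~\ref{T:rational} we prove that
$$
\W_\kappa\ \text{ is rational if and only if }\ k\leq h^\vee/6.
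$$

The proof of Theorem~\ref{T:main} squeezes $\gr\W_\kappa$ between two copies of
$W(k\Lambda_0)$. The upper bound is a presentation of $W(k\Lambda_0)$, which we
get from \cite{BK}, \cite{BPT}, \cite{PT} and the semi-infinite construction of
\cite{FS}. For the lower bound we apply the quantum reduction to
$L(\kappa_0\Lambda_0)\otimes L(k\Lambda_0)$. This idea comes from the Urod
algebras of Arakawa, T.~Creutzig and Feigin \cite{ACF}; see \cite{ACK} for
related work on minimal $W$-algebras. Simplicity is read off from the
subregular Kazhdan-Lusztig cell, whose role at these levels was found in
\cite{BKK}. For rationality we follow the route taken at admissible levels by
Arakawa and J.~van Ekeren \cite{AE} and R.~McRae \cite{Mc}, and we prove that
Zhu's algebra is semisimple. Here this rests on a trace estimate in A.~Premet's
presentation of the finite $W$-algebra \cite{Pr}.

\section{Affine Lie algebras and minimal $W$-algebras}

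Throughout, $\g$ is a complex simple Lie algebra of rank $\ell\geq2$ and of
type $C_\ell$, $D_4$, $E_6$, $E_7$, $E_8$ or $F_4$, the number $k$ is a
positive integer, and $\kappa$ is given by \eqref{E:kappa}. Fix a triangular
decomposition $\g=\n_-+\h+\n$ with maximal root $\theta$. Normalize the
invariant form by $\langle\theta,\theta\rangle=2$, use it to identify $\h$ with
$\h^*$, and choose root vectors with $\langle x_\alpha,x_{-\alpha}\rangle=1$.
Put $t_i=2/\langle\alpha_i,\alpha_i\rangle$, and let $\alpha_1$ be the unique
simple root not orthogonal to $\theta$.

We call the eigenvalue of $\theta\in\h$ the \emph{charge}. It defines a grading
$$
\g=\g_{-2}+\g_{-1}+\g_0+\g_1+\g_2,\qquad \g_2=\C x_\theta .
$$
The semisimple algebra $\g^\natural=[\g_0,\g_0]$ has Cartan subalgebra
$\h^\natural=\theta^\perp$ and simple roots $\alpha_2,\dots,\alpha_\ell$. The
centralizer of $x_\theta$ is
$$
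\q=\g^\natural+\g_1+\g_2 .
$$
Let $\Theta$ be the set of maximal roots of the simple ideals of $\g^\natural$.
These are long roots of $\g$; there are three for $D_4$ and one otherwise.

For a subalgebra $\mathfrak a\subset\g$ set
$\hat{\mathfrak a}=\mathfrak a\otimes\C[t,t^{-1}]+\C c$,
$a(n)=a\otimes t^n$ and $a(z)=\sum a(n)z^{-n-1}$. We give $a(n)$ the degree
$-n$. Let $V^k(\mathfrak a)$ be the universal affine vertex algebra of level
$k$. As usual, $M(\lambda)$ and $L(\lambda)$ are the Verma module and the
simple $\hat\g$-module of highest weight $\lambda$, and $\alpha_0=\delta-\theta$.

We recall the quantum reduction for the nilpotent element $x_\theta$, see
\cite{KW2}. It assigns to a $\hat\g$-module $M$ a complex $C(M)=M\otimes F$,
where $F$ is a vertex superalgebra of ghosts which does not depend on the
level. The differential has the form
\begin{equation}\label{E:differential}
d=\sum_{\langle\alpha,\theta\rangle<0}\operatorname{Res}_z\,
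x_\alpha(z)\otimes\varphi^\alpha(z)+1\otimes d_F .
\end{equation}
It commutes with $D=\deg+\frac12\theta(0)+D_F$, where $D_F\geq0$ is the
conformal grading of $F$. Denote the cohomology by $H^i(M)$ and put $H=H^0$.
The minimal $W$-algebra is $\W^\kappa=H(V^\kappa(\g))$, and $\W_\kappa$ is its
simple quotient. We write $T$ for the conformal vector, and we say that a
vector has weight $(\Delta,\mu)$ if it has conformal weight $\Delta$ and
$\h^\natural$-weight $\mu$. We use the following three facts.

\smallskip\noindent
(W1) \cite[Theorem 4.1]{KW2} The algebra $\W^\kappa$ is freely generated by
fields $J^a(z)=\sum J^a(n)z^{-n-1}$, where $a$ runs over a basis of $\q$ and
$a\mapsto J^a$ is linear and $\h^\natural$-equivariant. If $a$ has charge $j$,
then $J^a$ has conformal weight $1+j/2$. It is represented by a cocycle
$a(-1)\vac+\cdots$, where the dots stand for normally ordered products of
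ghosts, currents of charge $s$ with $0\leq s<j$, and their derivatives. For
$j=0$ this cocycle does not depend on the level.

\smallskip\noindent
(W2) \cite{A1} On $\g$-locally finite modules in the category $\mathcal O$ we
have $H^i=0$ for $i\neq0$, so $H$ is exact. It takes a highest weight module to
a highest weight module or to zero. If $\lambda(\alpha_0^\vee)\in\Z_{\geq0}$,
then $H(L(\lambda))=0$. Otherwise $H(L(\lambda))$ is simple, with highest weight
$(\Delta_\lambda-\frac12\lambda(\theta),\lambda|_{\h^\natural})$, where
$\Delta_\lambda$ is the lowest Sugawara weight of $L(\lambda)$. (In \cite{A1}
the nilpotent element is $x_{-\theta}$. On $\g$-locally finite modules the
reflection $s_\theta$ identifies the two functors.)

\smallskip\noindent
(W3) \cite{AM}, \cite{A2} For $B=L(\kappa_0\Lambda_0)$ we have $H(B)=\C$. The
algebra $\W_\kappa$ is $C_2$-cofinite for every $k$.

\section{Feigin-Stoyanovsky type subspaces $W(k\Lambda_0)$}

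The standard module $L(k\Lambda_0)$ is a vertex operator algebra with vacuum
$\vac=v_{k\Lambda_0}$, and
$$
W(k\Lambda_0)=U(\hat\q)\vac
$$
is a vertex subalgebra. We compare it with two algebras given by generators and
relations. Let $\widetilde W$ be the quotient of $V^k(\q)$ by the ideal
generated by the vectors $x_\gamma(-1)^{k+1}\vac$, $\gamma\in\Theta$. Let
$\widetilde\W$ be the quotient of $\W^\kappa$ by the ideal generated by
\begin{equation}\label{E:relations}
J^{x_\gamma}(-1)^{k+1}\vac,\qquad\gamma\in\Theta .
\end{equation}

In any quotient of $\W^\kappa$ let $F_p$ be the span of the vectors
$$
J^{a_1}(n_1)\cdots J^{a_s}(n_s)\vac,\qquad n_i\in\Z,
$$
for which the charges of $a_1,\dots,a_s$ add up to at most $p$. Then
$F_{-1}=0$. By the Jacobi identity every mode of a vector in $F_p$ maps
$F_{p'}$ to $F_{p+p'}$. Hence $\gr=\bigoplus F_p/F_{p-1}$ is a vertex algebra,
generated by the symbols $\bar J^a$. Our main result is:

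\begin{theorem}\label{T:main}
For every positive integer $k$:
\begin{enumerate}
\item The vectors \eqref{E:relations} generate the maximal ideal of
$\W^\kappa$, that is, $\W_\kappa=\widetilde\W$.
\item The assignment $\bar J^a\mapsto a(-1)\vac$ defines an isomorphism of
vertex algebras $\gr\W_\kappa\cong W(k\Lambda_0)$. It takes the conformal
grading to $\deg+\frac12\theta(0)$.
\end{enumerate}
\end{theorem}

The proof occupies the next three sections.

\section{Presentation of $W(k\Lambda_0)$}

In both $\widetilde W$ and $W(k\Lambda_0)$ the subspace
$U(\hat\g^\natural)\vac$ is the vacuum standard $\hat\g^\natural$-module of
level $k$. Real root vectors act nilpotently on $\hat\q$, so both algebras are
integrable $\hat\g^\natural$-modules. For a root $\alpha$ of $\g^\natural$ we
therefore have the Weyl group translation $e_\alpha=s_{\delta-\alpha}s_\alpha$,
see \cite[Section 8]{P}. It normalizes $\hat\n$ and commutes with the
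surjection $\widetilde W\to W(k\Lambda_0)$. Let $e$ be the product of the
$e_\alpha$ over the positive roots of $\g^\natural$.

\begin{lemma}\label{L:union}
Let $M$ be $\widetilde W$ or $W(k\Lambda_0)$, and let $P=U(\hat\n)\vac\subset M$.
Then $P\subset e^{-1}P\subset e^{-2}P\subset\cdots$, and the union of this
chain is $M$.
\end{lemma}

\begin{proof}
Up to a scalar, $e_\alpha\vac$ is obtained from $\vac$ by a power of
$x_\alpha(-1)$. So $e_\alpha P=U(\hat\n)e_\alpha\vac\subset P$ for $\alpha>0$,
and the chain increases.

The vector $e^{-m}\vac$ is an extremal vector of $U(\hat\g^\natural)\vac$ with
antidominant $\h^\natural$-weight. It is killed by
$(\n_-\cap\g^\natural)[t]$ and $t\h^\natural[t]$, so the Demazure module
$U(\g^\natural[t])e^{-m}\vac$ lies in $U(\hat\n)e^{-m}\vac=e^{-m}P$. These
Demazure modules exhaust $U(\hat\g^\natural)\vac$. Finally,
$M=U(\hat\n)U(\hat\g^\natural)\vac$ by the Poincar\'e-Birkhoff-Witt theorem.
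\end{proof}

For type $C_\ell$ we need difference conditions. Let $u_1,\dots,u_m$ be a basis
of $\C^m$ and put $x_{ij}=u_iu_j\in S^2(\C^m)$. Set
$$
\mathcal P_m=\C[x_{ij}(-n)\mid 1\leq i\leq j\leq m,\ n\geq1].
$$
Let $\mathcal I_m$ be the ideal generated by the coefficients of the series
$\big(\sum_{n\geq1}u^2(-n)z^n\big)^{k+1}$, $u\in\C^m$. A monomial
$\prod x_{ij}(-n)^{\pi_n(i,j)}$ satisfies the \emph{difference conditions} if
\begin{equation}\label{E:DC}
\sum_{[i,j]\in\mathcal Z}\pi_{n+1}(i,j)+\sum_{[i,j]\in\mathcal Z'}\pi_n(i,j)\leq k
\end{equation}
for all $n\geq1$, all $1\leq r\leq m$, and all chains $\mathcal Z$ of
subintervals of $[1,r]$ and $\mathcal Z'$ of subintervals of $[r,m]$. Here
chains are taken with respect to inclusion. By \cite{BPT} and \cite{T} these
monomials form a basis of $\mathcal P_m/\mathcal I_m$, which is the commutative
Feigin-Stoyanovsky type subspace for $C_m^{(1)}$. The case $m=2$ is in \cite{P}.

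We realize $\g$ of type $C_\ell$ as $S^2(\C^{2\ell})$, where
$u_1,\dots,u_{2\ell}$ have the weights
$\varepsilon_1,\dots,\varepsilon_\ell,-\varepsilon_\ell,\dots,-\varepsilon_1$.
Then $\q=S^2(\C^{2\ell-1})$. By \cite{PT} the monomials satisfying \eqref{E:DC}
for $m=2\ell$, with their factors in a certain fixed order, give a basis of
$L(k\Lambda_0)$ when applied to $\vac$. We always use that order.

\begin{proposition}\label{P:presentation}
The surjection $\widetilde W\to W(k\Lambda_0)$ is an isomorphism. In type
$C_\ell$ the monomial vectors satisfying \eqref{E:DC} for $m=2\ell-1$ form a
basis of $W(k\Lambda_0)$.
\end{proposition}

\begin{proof}
Let $\g$ be of type $C_\ell$. The stabilizer of $u_1$ in $Sp_{2\ell}$ is
connected and has Lie algebra $\q$, so it preserves every ideal of $V^k(\q)$.
The orbit of $u_2$ under this group is dense in $\C^{2\ell-1}$, and $x_\gamma$
is a multiple of $u_2^2$. Hence $u^2(z)^{k+1}=0$ on $\widetilde W$ for all
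$u\in\C^{2\ell-1}$. The graded space of the Poincar\'e-Birkhoff-Witt filtration
of $\widetilde W$ is therefore a quotient of
$\mathcal P_{2\ell-1}/\mathcal I_{2\ell-1}$, and the monomial vectors
satisfying \eqref{E:DC} span $\widetilde W$. Their images belong to the basis of
$L(k\Lambda_0)$ just described, so both claims follow.

In the other types M.~Butorac and S.~Ko\v zi\'c \cite{BK} proved that the kernel
of $V^k(\n)\to L(k\Lambda_0)$ is the ideal generated by the vectors
$x_{\alpha_i}(-1)^{t_ik+1}\vac$, $1\leq i\leq\ell$. For $i\geq2$ these vectors
vanish in $U(\hat\g^\natural)\vac\subset\widetilde W$. The root $\alpha_1$ is
long and has a long neighbor $\alpha_j$, and
$$
x_{-\alpha_j}(0)^{k+1}\,x_{\alpha_1}(0)^{k+1}\,x_{\alpha_j}(-1)^{k+1}\vac
$$
is a nonzero multiple of $x_{\alpha_1}(-1)^{k+1}\vac$. So this vector also
vanishes in $\widetilde W$. It follows that our surjection is injective on $P$,
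hence on every $e^{-m}P$. Now apply Lemma~\ref{L:union}.
\end{proof}

\section{Reduction of tensor products}

Let $L$ be any standard $\hat\g$-module of level $k$, and let $L^{(p)}$ be its
subspace of charge $p$. Then $B\otimes L$ is a module of level $\kappa$. Filter
the complex $C(B\otimes L)=C(B)\otimes L$ by the subspaces
$$
F_p=\bigoplus_{j\leq p}C(B)\otimes L^{(j)} .
$$
By \eqref{E:differential} its differential is $d_B\otimes1+d'$, where $d_B$ is
the differential of $C(B)$ and $d'$ strictly lowers the charge in $L$. So the
$F_p$ are subcomplexes, and they induce a filtration on cohomology.

\begin{lemma}\label{L:symbol}
Taking the component of top charge of a cocycle gives an isomorphism
$$
\sigma\colon\gr H(B\otimes L)\to H(B)\otimes L=L,
$$
which takes $D$ to $\deg+\frac12\theta(0)$. For $L=L(k\Lambda_0)$ it is an
isomorphism of vertex algebras, and for general $L$ it is an isomorphism of
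modules over this vertex algebra.
\end{lemma}

\begin{proof}
On $C(B)$ we have $D\geq0$. On $L$ the square of the charge is bounded by a
linear function of the degree, so the sum of the eigenspaces of
$\deg+\frac12\theta(0)$ with eigenvalue below a given bound is finite
dimensional. Hence the filtration is finite on each eigenspace of $D$, and its
spectral sequence converges. The first page is $H^\bullet(B)\otimes L$. By (W2)
and (W3) it equals $L$ and lies in cohomological degree $0$, so the spectral
sequence degenerates. Finally, $\sigma$ respects vertex operators because the
charge is additive.
\end{proof}

The diagonal map $V^\kappa(\g)\to B\otimes L(k\Lambda_0)$ induces a
homomorphism of vertex algebras
$$
\phi\colon\W^\kappa\to H(B\otimes L(k\Lambda_0)),
$$
which takes the conformal grading to $D$.

\begin{lemma}\label{L:generators}
If $a\in\q$ has charge $j$, then $\phi(J^a)$ lies in $F_j$ and has the symbol
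$a(-1)\vac$. Moreover, $\phi$ kills the vectors \eqref{E:relations}.
\end{lemma}

\begin{proof}
Substitute $b\otimes1+1\otimes b$ for each current $b$ in the cocycle from
(W1). For $j=1$ the dots contain only currents of charge $0$. For $j=2$ each
term in the dots contains at most one current of charge $1$, because such a
current has conformal weight $3/2$. In both cases the top component is
$\vac\otimes a(-1)\vac$. For $j=0$ we get $\vac\otimes a(-1)\vac$ plus a cocycle
of $C(B)$ of weight $1$, and the class of the latter in $H(B)=\C$ is zero.

By Lemma~\ref{L:symbol} it remains to check that $L(k\Lambda_0)$ has no nonzero
vector of $\h^\natural$-weight $(k+1)\gamma$ on which
$\deg+\frac12\theta(0)=k+1$. The reflection $s_{\delta-\gamma}$ would preserve
the charge of such a vector and lower its degree by $k+2$. This is impossible,
because $\deg+\frac12\theta(0)\geq0$ on $L(k\Lambda_0)$.
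\end{proof}

\begin{proposition}\label{P:flat}
The map $\phi$ induces an embedding of $\widetilde\W$, and $\sigma\circ\gr\phi$
is an isomorphism $\gr\widetilde\W\cong W(k\Lambda_0)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:generators} we have a surjection
$\psi=\sigma\circ\gr\phi\colon\gr\widetilde\W\to W(k\Lambda_0)$ with
$\psi(\bar J^a)=a(-1)\vac$.

Let $a,b\in\q$ have charges $i,j$, and let $n\geq0$. The vector $J^a(n)J^b$ has
conformal weight $1-n+(i+j)/2$. Expand it in monomials
$J^{a_1}(-n_1)\cdots J^{a_s}(-n_s)\vac$ with all $n_r\geq1$. A monomial of total
charge $p$ has conformal weight $\sum n_r+p/2$, so $p\geq i+j$ forces
$\sum n_r\leq1-n$. Therefore in $\gr\widetilde\W$
$$
\bar J^a(0)\bar J^b=\bar J^y,\qquad \bar J^a(1)\bar J^b=\eta\vac,\qquad
\bar J^a(n)\bar J^b=0\quad(n\geq2)
$$
for some $y\in\q$ and $\eta\in\C$. Applying $\psi$ we find $y=[a,b]$ and
$\eta=k\langle a,b\rangle$. So the symbols satisfy the relations of $V^k(\q)$,
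and by \eqref{E:relations} we obtain surjections
$$
\widetilde W\to\gr\widetilde\W\xrightarrow{\ \psi\ }W(k\Lambda_0).
$$
The composition is bijective by Proposition~\ref{P:presentation}, so $\psi$ is
bijective. Since $\gr\phi$ is injective on $\gr\widetilde\W$ and $F_{-1}=0$, the
map $\phi$ is injective on $\widetilde\W$.
\end{proof}

\section{Proof of simplicity}

Let $V$ be the image of $V^\kappa(\g)$ in $B\otimes L(k\Lambda_0)$. By exactness
of $H$ and Proposition~\ref{P:flat} we have $H(V)=\widetilde\W$. To finish the
proof of Theorem~\ref{T:main} we must show that $H(V)$ is simple.

\medskip\noindent{\bf Step 1.}
Let $G$ be the common integral Weyl group of $\kappa_0\Lambda_0$ and
$\kappa\Lambda_0$. Let $\xi_0$ and $\xi$ be the dominant weights in the
$G$-orbits of $\kappa_0\Lambda_0+\hat\rho$ and $\kappa\Lambda_0+\hat\rho$; both
have positive level. Write $[\eta]=\ch M(\eta-\hat\rho)$ and
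$$
\ch B=\sum_{y\in G}a(y)[y\xi_0],\qquad \ch L(k\Lambda_0)=\sum_\eta m(\eta)e^\eta .
$$
Since $m$ is $G$-invariant, the character of the tensor product is
$\sum m(\eta)a(y)[y(\xi_0+\eta)]$. Its part supported on the orbit $G\xi$ is
\begin{equation}\label{E:block}
\sum_{y\in G}b(y)[y\xi],\qquad b(y)=\sum_x m(x\xi-\xi_0)\,a(yx^{-1}),
\end{equation}
where $x$ runs over representatives of $G$ modulo the stabilizer of $\xi$. The
sum over $x$ is finite: $m(\eta)\neq0$ implies $\langle\eta,\eta\rangle\leq0$,
whereas the square of $x\xi-\xi_0$ tends to $+\infty$ with the translation part
of $x$.

By the linkage principle, every composition factor $L(\lambda)$ of the highest
weight module $V$ has $\lambda+\hat\rho\in G\xi$. So $\ch L(\lambda)$ occurs in
the expansion of \eqref{E:block} in irreducible characters.

In types $C_\ell$ and $F_4$ both levels are admissible, and by \cite{KW1} we may
take for $a$ the sign character. Then $b$ is a multiple of the sign character,
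and \eqref{E:block} is a multiple of $\ch L(\kappa\Lambda_0)$. Thus $V$ is
simple, and so is $H(V)$ by (W2).

\medskip\noindent{\bf Step 2.}
Now let $\g$ be of type $D_4$, $E_6$, $E_7$ or $E_8$. Then $G$ is the affine
Weyl group, and its Dynkin diagram is a tree. For a node $i$ let
$w_i=s_0s_1\cdots s_i$ be the product of the simple reflections along the path
from $0$ to $i$; in particular $w_0=s_0$. Let $\Sigma$ consist of $1$ and all
the $w_i$.

Let $C_w=\sum_yP_{y,w}(1)\,y$ be the Kazhdan-Lusztig basis of $\C[G]$, and let
$a_w$ be the dual family of functions on $G$. The elements $w\neq1$ with a
unique reduced expression form the two-sided cell on which Lusztig's
$\mathbf a$-function is $1$, and the $w_i$ form one of its right cells
\cite{Lu1}. Distinct right cells with the same value of $\mathbf a$ are
incomparable \cite{Lu2}. Hence the $C_w$ with $w\notin\Sigma$ span a right
ideal. Its annihilator
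$$
\mathcal E=\operatorname{span}\{a_w\mid w\in\Sigma\}
$$
is therefore stable under right translations.

Let $\eta$ be dominant integral of positive level, with stabilizer $G_\eta$. By
the theorem of M.~Kashiwara and T.~Tanisaki \cite{KT},
\begin{equation}\label{E:KT}
\sum_ya_w(y)[y\eta]=
\begin{cases}\ch L(w\eta-\hat\rho)&\text{if $w$ is the longest element of $wG_\eta$,}\\
0&\text{otherwise.}\end{cases}
\end{equation}
(The second case holds because $a_w(ys)=-a_w(y)$ whenever $ws>w$.)

Number the nodes from $0$ to the branch node as $0,1,\dots,n$; then
$n=h^\vee/6$. For $0\leq j\leq n$ the weight $-(j+1)\Lambda_0+\hat\rho$ has the
label $-j$ at the node $0$ and the label $1$ elsewhere. Applying
$s_0,\dots,s_{j-1}$ in turn, we reach the weight with the label $0$ at the node
$j$ and the label $1$ elsewhere. For $j=n$ this shows that we may take
$a=a_{w_n}$. Consequently $b\in\mathcal E$.

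\medskip\noindent{\bf Step 3.}
Suppose that $\kappa=-j-1<0$. Then $G_\xi=\{1,s_j\}$ and
$\kappa\Lambda_0+\hat\rho=w_j\xi$. The only $w\in\Sigma$ with $ws_j<w$ is $w_j$.
By \eqref{E:KT} the sum \eqref{E:block} is a multiple of
$\ch L(\kappa\Lambda_0)$. So $V$ is simple, and so is $H(V)$.

Suppose that $\kappa\geq0$. Then $\xi=\kappa\Lambda_0+\hat\rho$, and all
composition factors of $V$ have the form $L(w\xi-\hat\rho)$ with $w\in\Sigma$.
The functor $H$ kills the factor with $w=1$. If the node $i$ is at distance $r$
from $0$, then
$$
w_i\xi-\hat\rho=\kappa\Lambda_0-(\kappa+1+r)\alpha_0-\gamma_1-\dots-\gamma_r,
$$
where $\gamma_p$ is the sum of the first $p$ simple roots on the path from $1$
to $i$. The projection of $-\alpha_1$ to $\h^\natural$ is
$\omega=\frac12\theta-\alpha_1$. By (W2) the corresponding factor of $H(V)$ is
simple, and for $r\geq1$ its highest weight $(\Delta,\mu)$ satisfies
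$$
\Delta=r/2,\qquad\langle\mu,\omega\rangle=r/2+1 .
$$
But all weights of $\W^\kappa$ satisfy $\langle\mu,\omega\rangle\leq\Delta$,
because the weights of its generators do. So only $r=0$ can occur. That factor
has highest weight $(0,0)$, hence it occurs once. Thus $H(V)$ is simple, and
Theorem~\ref{T:main} is proved.\qed

\medskip
For $\g$ of type $D_4$, $E_6$, $E_7$ or $E_8$, Arakawa and Moreau \cite{AM}
constructed for each $\gamma\in\Theta$ a nonzero singular vector
$v_\gamma\in V^\kappa(\g)$ of degree $2(k+1)$ and $\h$-weight
$(k+1)(\theta+\gamma)$. We can now prove their conjecture on these vectors.

\begin{corollary}\label{C:ideal}
For $-h^\vee/6\leq\kappa\leq-1$ the vectors $v_\gamma$ generate the maximal
ideal of $V^\kappa(\g)$.
\end{corollary}

\begin{proof}
Every composition factor $L(\lambda)$ of $V^\kappa(\g)$ has
$\lambda(\alpha_0^\vee)=\kappa-\lambda(\theta)<0$. So $H$ kills no nonzero
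subquotient of $V^\kappa(\g)$. Let $N$ be the ideal generated by the $v_\gamma$.
By (W2) the ideal $H(N)\subset\W^\kappa$ contains a nonzero vector of weight
$(k+1,(k+1)\gamma)$ for each $\gamma$. This weight space of $\W^\kappa$ is
spanned by \eqref{E:relations}. By Theorem~\ref{T:main} the surjection
$H(V^\kappa(\g)/N)\to H(L(\kappa\Lambda_0))$ is then bijective. Hence
$V^\kappa(\g)/N=L(\kappa\Lambda_0)$.
\end{proof}

\section{Characters and simple current operators}

For integers $m_i^{(a)}$, where $1\leq a\leq\ell$ and $1\leq i\leq t_ak$, set
$$
Q(m)=\frac12\sum_{a,b,i,j}\langle\alpha_a,\alpha_b\rangle\min(t_bi,t_aj)\,
m_i^{(a)}m_j^{(b)},\qquad \alpha(m)=\sum_{a,i}i\,m_i^{(a)}\alpha_a .
$$
Write $(q)_n=(1-q)\cdots(1-q^n)$.

\begin{corollary}\label{C:fermionic}
The character of $\W_\kappa$ with respect to the conformal weight and
$\h^\natural$ is
$$
\frac1{(q)_\infty^{\ell-1}}\sum_m
\frac{q^{Q(m)+\langle\alpha(m),\theta\rangle/2}\;e^{\alpha(m)|_{\h^\natural}}}
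{\prod'_{a,i}(q)_{m_i^{(a)}}} .
$$
Here the variables $m^{(a)}_{t_ak}$ with $a\geq2$ run over $\Z$ and are omitted
from the product, and all other variables run over $\Z_{\geq0}$.
\end{corollary}

\begin{proof}
By \cite{B} and \cite{BK} the principal subspace $P=U(\hat\n)\vac$ has the
character $\sum_{m\geq0}q^{Q(m)}e^{\alpha(m)}/\prod(q)_{m_i^{(a)}}$. The
operator $e^{-N}$ is the translation by $-\sum_{a\geq2}Nr_a\alpha_a^\vee$, where
all $r_a>0$. It changes $q^{Q(m)}e^{\alpha(m)}$ by subtracting $Nr_a$ from
$m^{(a)}_{t_ak}$. Let $N\to\infty$ and use Lemma~\ref{L:union} and
Theorem~\ref{T:main}.
\end{proof}

Next we interpret the usual grading of $W(k\Lambda_0)$ by degree. Put
$\beta=\varepsilon_1+\dots+\varepsilon_\ell$ in type $C_\ell$ and
$\beta=\theta-\alpha_1$ otherwise. Then $\beta$ is a coweight, we have
$\langle\alpha,\beta\rangle\geq-1$ for all roots $\alpha$ of $\q$, and
$$
\omega=\beta-\tfrac12\theta\in\h^\natural .
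$$
Let $\mathbb V$ be the vertex algebra $\W_\kappa$ with the conformal vector
$T-\partial J^\omega$. In it $J^{x_\alpha}$ has the weight
$1+\langle\alpha,\beta\rangle$. So $\mathbb V$ is a $\Z_{\geq0}$-graded simple
$C_2$-cofinite vertex operator algebra. Its weight spaces are finite dimensional,
since those of $\deg+\beta(0)$ on $L(k\Lambda_0)$ are.

Twisting by H.~Li's invertible operator $\Delta(\omega,z)$ \cite{Li} turns a
$\Z_{\geq0}$-graded $\mathbb V$-module into a Ramond twisted $\W_\kappa$-module
on the same graded space. The normalized character does not change.

\begin{theorem}\label{T:modular}
Let $c_k=k\dim\q/(\kappa+h^\vee)$. Then
$q^{-c_k/24}\tr_{W(k\Lambda_0)}q^{\deg}$ is the normalized character of a
Ramond twisted $\W_\kappa$-module. It satisfies a modular linear differential
equation for $SL_2(\Z)$.
\end{theorem}

\begin{proof}
As in \cite[Section 5]{P}, there are a standard module $L$ of level $k$ and a
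linear bijection $[\beta]\colon L\to L(k\Lambda_0)$ such that
$$
a(n)[\beta]=[\beta]\big(a(n+\langle\alpha,\beta\rangle)
+k\langle a,\beta\rangle\delta_{n,0}\big)
$$
for $a\in\g$ of weight $\alpha$. It takes $\deg+\beta(0)$ to $\deg$, up to a
constant. By Lemma~\ref{L:symbol} the lowest eigenspace of $D+J^\omega(0)$ on
$H(B\otimes L)$ is therefore spanned by one vector $v$, with symbol
$[\beta]^{-1}\vac$. Let $M$ be the $\W_\kappa$-module generated by $v$, filtered
by the total charge of the operators applied to $v$.

The operators
$\bar J^a(n+\langle\alpha,\beta\rangle)+k\langle a,\beta\rangle\delta_{n,0}$
define an action of $\hat\q$ on $\gr M$ in which $x_\gamma(z)^{k+1}=0$. They
kill $v$ for $n>0$. They also kill $v$ for $n=0$. Indeed,
$J^a(\langle\alpha,\beta\rangle)v\in\C v$, so the symbol is zero if $a$ has
positive charge, and $\g^\natural$ acts trivially on the line $\C v$. We obtain
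surjections
$$
\widetilde W\to\gr M\to U(\hat\q)[\beta]^{-1}\vac=[\beta]^{-1}W(k\Lambda_0),
$$
which are bijective by Proposition~\ref{P:presentation}. So the Ramond twist of
$M$ has the normalized character $q^{h-c/24}\tr_{W(k\Lambda_0)}q^{\deg}$, where
$h$ is its lowest conformal weight and
$$
c=\frac{\kappa\dim\g}{\kappa+h^\vee}-6\kappa+h^\vee-4
$$
is the central charge of $\W_\kappa$ \cite{KW2}.

To find $h$, take $a,b\in\g_1$ with $[a,b]\neq0$. By \cite{AKMPP}, up to a
common nonzero factor,
$$
J^a(0)J^b\equiv-2(\kappa+h^\vee)T,\qquad J^a(1)J^b\equiv0,\qquad
J^a(2)J^b=4p\,\vac .
$$
The congruences are modulo vectors of positive weight in the affine subalgebra.
The constant is $p=k(k+(\ell+1)/2)$ for $C_\ell$ and $p=k(k+h^\vee/6-1)$
otherwise. In the twisted module $v$ is a vacuum vector for $\hat\g^\natural$,
and the zero modes of $J^a$ and $J^b$ kill it. Their commutator gives
$-2(\kappa+h^\vee)h+\binom{1/2}{2}4p=0$. Thus $h=-p/(4(\kappa+h^\vee))$, and
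substitution yields $c-24h=c_k$.

The last claim is Zhu's theorem \cite{Z} (see also \cite{Mi}, \cite{AK}) for the
module $M$ over the $C_2$-cofinite algebra $\mathbb V$.
\end{proof}

For $E_8$ we have $\dim\q=190$ and $\kappa+h^\vee=k+24$, in agreement with
\cite{LSW}.

\section{Rationality}

In types $C_\ell$ and $F_4$ the algebra $\W_\kappa$ is rational for all $k$ by
\cite{Mc}. In this section $\g$ is of type $D_4$, $E_6$, $E_7$ or $E_8$, and
$n=h^\vee/6$.

\begin{theorem}\label{T:rational}
The vertex operator algebra $\W_\kappa$ is rational if and only if $k\leq n$,
that is, if and only if $\kappa<0$.
\end{theorem}

The $\g^\natural$-module $\g_1$ is minuscule, with highest weight $\omega$ and
$\langle\omega,\omega\rangle=3/2$. Let $(y_i)$ be an orthonormal basis of
$\g^\natural$ and put $\Omega=\sum y_i^2$. We write $\Omega(\mu)$ for the value
of $\Omega$ on the simple module $V(\mu)$.

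The Ramond twisted Zhu algebra of $\W^\kappa$ is the finite $W$-algebra $A$ of
$x_\theta$ \cite{DK}. We need two facts about it.

\smallskip\noindent
(A1) \cite{Pr} The algebra $A$ is generated by $\g^\natural$, a copy
$\{G^u\mid u\in\g_1\}$ of the module $\g_1$, and the Casimir element $C$ of $\g$,
which is central. Ordered monomials in these generators form a basis. With
$\{u,v\}=\langle x_{-\theta},[u,v]\rangle$, Premet's relation can be written as
$$
2[G^u,G^v]=\{u,v\}(C-c_0-\Omega)+\sum_{i,j}\{[y_i,u],[y_j,v]\}(y_iy_j+y_jy_i),
$$
where $c_0=-8,-36,-84,-240$ for $D_4$, $E_6$, $E_7$, $E_8$.

\smallskip\noindent
(A2) \cite{Pr}, \cite{J} (see also \cite{Pe}) Finite dimensional simple
$A$-modules correspond bijectively, preserving central characters, to the
primitive ideals of $U(\g)$ attached to the minimal nilpotent orbit. For our
$\g$ these central characters are integral, and a singular one belongs to at
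most one such module.

\smallskip
Let $u,v\in\g_1$ have the $\h^\natural$-weights $\nu$ and $-\nu$. Since the form
$\{\cdot,\cdot\}$ is invariant and $\g_1$ is minuscule, (A1) shows that
$[G^u,G^v]$ is a nonzero multiple of
\begin{equation}\label{E:diagonal}
C-c_0-\Omega-2\nu^2-\sum_{\alpha>0}\langle\nu,\alpha\rangle^2
(x_\alpha x_{-\alpha}+x_{-\alpha}x_\alpha).
\end{equation}
Here $\nu^2\in S(\h^\natural)$, and the sum is over the positive roots of
$\g^\natural$. For $x\in\h^\natural$ the mean of $\langle\nu,x\rangle^2$ over
the weights of $\g_1$ is $3\langle x,x\rangle/(2\ell-2)$. Averaging
\eqref{E:diagonal} over $\nu$, we get
\begin{equation}\label{E:trace}
C-c_0-s\,\Omega\in[A,A],\qquad s=1+\frac3{\ell-1}.
\end{equation}

\begin{lemma}\label{L:semisimple}
A finite dimensional $A$-module on which $x_\gamma^{n+1}=0$ for all
$\gamma\in\Theta$ is completely reducible.
\end{lemma}

\begin{proof}
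The weights of such modules lie in the finite set $\Pi$ of weights $\mu$ with
$\langle\mu,\alpha\rangle\leq n$ for all roots $\alpha$ of $\g^\natural$. No
vertex of the fundamental alcove of $\g^\natural$ is longer than $\omega$. Hence
$|\mu|\leq n|\omega|$ on $\Pi$, and $\langle\cdot,\omega\rangle$ attains its
maximum on $\Pi$ only at $n\omega$.

Order the weights by a generic linear form so close to
$\langle\cdot,\omega\rangle$ that $n\omega$ is still the largest element of
$\Pi$. Apart from $\h^\natural$ and $C$, all generators in (A1) have nonzero
weight. The usual highest weight argument therefore shows two things. A simple
module is determined by its highest weight and the value of $C$. A
self-extension of a simple module splits if $C$ acts on it by a scalar.

\medskip\noindent{\bf Step 1.}
Consider a self-extension of a simple module $E$. It splits over $\g^\natural$,
so we may write it as $E\otimes\C[\epsilon]/(\epsilon^2)$, where $A$ acts
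$\C[\epsilon]$-linearly and $\g^\natural$ acts on the first factor. Then $C$
acts as $c'+c''\epsilon$ with $c',c''\in\C$. The trace of \eqref{E:trace} over
$\C[\epsilon]/(\epsilon^2)$ gives
\begin{equation}\label{E:mean}
c'+c''\epsilon=c_0+s\,\frac{\tr_E\Omega}{\dim E}.
\end{equation}
So $c''=0$, and the extension splits.

\medskip\noindent{\bf Step 2.}
It remains to show that a simple module $E$ with weights in $\Pi$ is determined
by its central character. By (A2) we may assume that this character is regular
and integral. It is then the central character of a finite dimensional
$\g$-module, so $C\geq0$ on $E$. By \eqref{E:mean} the module $E$ contains some
$V(\mu)$ with $\Omega(\mu)\geq-c_0/s$. The table lists the largest values of
$\Omega$ on dominant weights in $\Pi$, in Bourbaki's numbering for
$\g^\natural$.
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c|l|l}
\g&\g^\natural&n&-c_0/s&\text{all $\mu$ with }\Omega(\mu)\geq-c_0/s&\text{next value}\\ \hline
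D_4&A_1^3&1&4&\Omega(\omega)=\frac92&3\\
E_6&A_5&2&\frac{45}2&\Omega(2\omega)=24&\Omega(\omega_2+\omega_3)=\frac{131}6\\
E_7&D_6&3&56&\Omega(\frac32,\frac32,\frac32,\frac32,\frac32,m)=\frac{225}4+m^2
&\Omega(\omega_4+\omega_6)=\frac{105}2\\
E_8&E_7&5&168&\Omega(5\omega)=\frac{345}2&\Omega(\omega_6+3\omega_7)=\frac{325}2
\end{array}
$$
In the third row $m\in\{\pm\frac12,\pm\frac32\}$ and
$\omega=\frac12(1,\dots,1)$. In the other rows $\mu=n\omega$.

In the third row take $\nu=\frac12(1,1,-1,-1,-1,-1)$. Each of $\mu\pm\nu$ has at
least two coordinates equal to $2$, so neither lies in $\Pi$. Hence
\eqref{E:diagonal} kills the highest weight vector of $V(\mu)$, and
\begin{align*}
C&=-84+\Big(\frac{225}4+m^2\Big)+\frac12\Big(m+\frac32\Big)^2+\Big(m+\frac{39}2\Big)\\
&=\frac32\Big(m-\frac32\Big)\Big(m+\frac{19}6\Big).
\end{align*}
Since $C\geq0$, we get $m=\frac32$, and again $\mu=n\omega$.

So in every case $E$ has the highest weight $n\omega$, and it is determined by
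the value of $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rational}]
Let $k\leq n$. McRae \cite{Mc} proved that a $\Z_{\geq0}$-graded, simple,
self-contragredient, $C_2$-cofinite vertex operator algebra is rational if its
Zhu algebra is semisimple. We apply this to $\mathbb V$.

The Zhu algebra of $\mathbb V$ is finite dimensional. Each of its modules $E$ is
the top of a $\Z_{\geq0}$-graded $\mathbb V$-module. After the twist by
$\Delta(\omega,z)$ it is the top of a Ramond twisted $\W_\kappa$-module, and the
zero modes span the same space of operators on $E$. So $E$ is an $A$-module with
the same submodules. By \eqref{E:relations} we have $x_\gamma^{k+1}=0$ on $E$.
Hence the Zhu algebra is semisimple by Lemma~\ref{L:semisimple}.

The contragredient $\mathbb V'$ is a simple module. For $a\in\h^\natural$ the
Virasoro mode $L(1)$ of $\mathbb V$ maps $J^a$ to $2k\langle\omega,a\rangle\vac$.
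So, with weights measured by $T$, the dual of the weight space $(\Delta,\mu)$ has
the weight
$$
\big(\Delta+2\langle\mu,\omega\rangle+2k\langle\omega,\omega\rangle,\ -\mu-2k\omega\big).
$$
Up to the sign of the second entry, this is the translation by
$2\omega=\theta-2\alpha_1$. That vector lies in the root lattice of
$\g^\natural$, so the translation preserves the character of $\W_\kappa$. Thus
$\mathbb V'$ has highest weight $(0,0)$, and $\mathbb V'\cong\mathbb V$.

We conclude that $\mathbb V$ is rational. All its weak modules are
$\Z_{\geq0}$-gradable \cite{Mi}, hence completely reducible. This property does
not involve the conformal vector, so $\W_\kappa$ is rational.

Now let $\kappa\geq0$. Choose an integral weight
$\lambda=\sum\lambda_i\Lambda_i$ of level $\kappa$ with $\lambda_i\geq0$ for
$i\geq2$. We take $(\lambda_0,\lambda_1)=(-3,2)$ if $\g=E_8$ and $\kappa$ is odd,
and $(\lambda_0,\lambda_1)=(-2,1)$ otherwise. Such a weight exists, because the
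node $1$ has the mark $2$, and some node $i\geq2$ has the mark $1$ (the mark $2$
for $E_8$). Then $\Lambda=\lambda-\kappa_0\Lambda_0$ is dominant of level $k$.
Let $N\subset B\otimes L(\Lambda)$ be the highest weight module generated by
$u=\vac\otimes v_\Lambda$. With the Chevalley generators $f_i$, the vector
$$
(\lambda_1+1)f_0f_1u-\lambda_1f_1f_0u
$$
is singular, because $\lambda_0+\lambda_1+1=0$. It is nonzero, because it
contains the term $-\lambda_1f_1f_0\vac\otimes v_\Lambda$. Both $\lambda$ and
$\lambda-\alpha_0-\alpha_1$ are negative on $\alpha_0^\vee$. By (W2), $H(N)$ is
a highest weight module of length at least two, so it is not completely
reducible. Since $N$ is a $V$-module, $H(N)$ is a module over $H(V)=\W_\kappa$.
Hence $\W_\kappa$ is not rational.
\end{proof}

\section{A connection with monomial bases for $C_{2\ell-1}^{(1)}$}

Let $\g$ be of type $C_\ell$, so that $\q=S^2(\C^{2\ell-1})$ and
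$\kappa=k-\frac12$. Let $R=\W_\kappa/C_2(\W_\kappa)$. The arc algebra
$J_\infty R$ surjects onto the graded algebra of Li's filtration of $\W_\kappa$,
and $\W_\kappa$ is called \emph{classically free} if this map is bijective
\cite{EH}.

\begin{theorem}\label{T:basis}
The ordered monomial vectors
$$
\prod J^{x_{ij}}(-n)^{\pi_n(i,j)}\,\vac,\qquad 1\leq i\leq j\leq2\ell-1,\quad n\geq1,
$$
satisfying the difference conditions \eqref{E:DC} form a basis of the simple
minimal $W$-algebra of $\mathfrak{sp}_{2\ell}$ at level $k-\frac12$. This
algebra is classically free.
\end{theorem}

\begin{proof}
By Theorem~\ref{T:main} and Proposition~\ref{P:presentation} the symbols of
these vectors form a basis of $\gr\W_\kappa$. This proves the first claim. It
also shows that $F_p$ is spanned by such vectors of charge at most $p$.

Write $R=S(\q)/\mathfrak a$. The span of the polynomials $(u^2)^{k+1}$,
$u\in\C^{2\ell-1}$, is graded by charge. Let $f$ be an element of this span of
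charge $p$. Then $f$, symmetrized and evaluated on the operators $a(-1)$, kills
$\vac$ in $W(k\Lambda_0)$. So the same expression in the $J^a(-1)$ takes $\vac$
into $F_{p-1}$. Hence $\mathfrak a$ contains an element equal to $f$ plus terms
of lower charge and the same conformal weight.

The derivation of $J_\infty S(\q)=\mathcal P_{2\ell-1}$ preserves the charge. It
follows that the graded algebra of the charge filtration of $J_\infty R$ is a
quotient of $\mathcal P_{2\ell-1}/\mathcal I_{2\ell-1}$. By the first claim the
latter has the same dimension as $\W_\kappa$ in each conformal weight. So the
surjection from $J_\infty R$ is bijective.
\end{proof}

Thus for every $m$ the basis of $\mathcal P_m/\mathcal I_m$ is also a basis of a
rational vertex operator algebra. For $m=2\ell$ this is the affine algebra of
\cite{P} and \cite{PT}. For $m=2\ell-1$ it is the $W$-algebra of
Theorem~\ref{T:basis}, and for $m=1$ it is the Virasoro minimal model of
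\cite{FF}.

\end{document}
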